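\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\s}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{The local density profile of activated random walk on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Start activated random walk on $\Z$ from $n$ particles at the origin. We find the probability that a site ends up occupied, uniformly over all sites and with a power-law error. It is close to the critical density $\rho_c$ across the whole aggregate, and falls to zero along a Gaussian distribution function in windows of width $\sqrt n$ around $\pm n/(2\rho_c)$. We also obtain the joint law of nearby sites.
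\end{abstract}
\maketitle

\section{Introduction}

A slowly loaded system that sheds its load in avalanches of every size is said to display \emph{self-organized criticality} \cite{BTW}. \emph{Activated random walk} (ARW) is a leading mathematical model of this behavior. Active particles jump as simple random walks at rate $1$. A lone particle falls asleep at rate $\lambda\in(0,\infty)$, and wakes when another reaches its site. Two versions concern us.

\medskip\noindent\textbf{Point-source model.}
Stabilize $n$ active particles placed at $0\in\Z$. Let $\bP_n$ be the law of the final configuration $\eta\in\{0,\s\}^\Z$, where $\s$ denotes a sleeping particle. The \emph{aggregate} $\cA_n=\ii{E_-,E_+}$ is the set of visited sites.

\medskip\noindent\textbf{Driven-dissipative model.}
On a finite interval $V$, repeatedly add a particle and stabilize, discarding particles that leave $V$. Let $\pi_V$ be the stationary law, and let $S_n$ be the number of particles under $\pi_{\ii{1,n}}$.

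\medskip
Hoffman, Johnson and Junge \cite{HJJ} proved that $\bE S_n/n$ converges to the critical density $\rho_c\in(0,1)$, and that the aggregate has radius $(1+o(1))n/(2\rho_c)$; see also \cite{Forien}. Johnson, Junge and Meisel \cite{JJM} showed that the stationary density is near $\rho_c$ on subintervals down to logarithmic length. For single sites, Hoffman, Richey and Son \cite{HRS} proved that
\begin{equation}\label{eq:HRS}
\bP_n(\eta(i)=\s)=\rho_c+o(1)\qquad\text{when }|i|\le(1-\eps)n/2 .
\end{equation}
Their window covers at most a fraction $\rho_c$ of the aggregate, and their method gives no rate.

Our main result removes all restrictions on the site and supplies a rate. Let $\Phi$ be the standard normal distribution function, and put
\[
\theta_n(i)=\Phi\Bigl(\frac{n/2-\rho_c|i|}{\sqrt{n/12}}\Bigr),\qquad \Delta_n(i)=\frac n{2\rho_c}-|i| .
\]

\begin{theorem}\label{thm:main}
For every $\lambda\in(0,\infty)$ there are $\gamma,C>0$ such that, for all $n\ge1$ and all $i\in\Z$,
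\begin{equation}\label{eq:main}
\bigl|\bP_n(\eta(i)=\s)-\rho_c\,\theta_n(i)\bigr|\le Cn^{-\gamma}.
\end{equation}
Moreover, for each $\eps>0$, if $\Delta_n(i)\ge n^{1/2+\eps}$ then
\begin{equation}\label{eq:bulk}
0\le\rho_c-\bP_n(\eta(i)=\s)\le C_\eps\,\Delta_n(i)^{-1/2-\gamma}.
\end{equation}
\end{theorem}

Thus the conclusion of \eqref{eq:HRS} holds along a sequence $i(n)$ \emph{if and only if} $\Delta_n(i(n))/\sqrt n\to+\infty$. In the window of \eqref{eq:HRS}, the error is $O(n^{-1/2-\gamma})$. The profile also governs events involving several sites.

\begin{prop}\label{prop:law}
There is a shift-invariant measure $\alpha$ on $\{0,\s\}^\Z$ of density $\rho_c$ such that, for every finite interval $W$ and every $i\in W$,
\[
\TV\bigl(\bP_n|_W,\ \theta_n(i)\,\alpha|_W+(1-\theta_n(i))\,\delta_\varnothing\bigr)\le C|W|n^{-\gamma},
\]
where $\varnothing$ is the empty configuration. If $\Delta_n\ge\Delta\ge n^{1/2+\eps}$ on $W$, then $\TV(\bP_n|_W,\alpha|_W)\le C_\eps|W|\Delta^{-1/2-\gamma}$.
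\end{prop}

For fixed $W$, this gives the microscopic limit conjectured by Levine and Silvestri \cite{LS} in dimension one, with a rate. Gaussian edge fluctuations are known for internal diffusion limited aggregation (IDLA), the case $\lambda=\infty$, through \cite{Mit}, and for a stochastic sandpile \cite{BKU}. Like \cite{BKU}, we derive them from the center of mass. The difficulty for ARW is to show that the holes in the aggregate do not contribute at order $\sqrt n$.

\subsection{Outline and Overview}
Section~\ref{sec:mono} shows that extra particles stochastically enlarge the final configuration. This is needed only for \eqref{eq:bulk} and Proposition~\ref{prop:law}. Sections~\ref{sec:layer} and~\ref{sec:var} show that a version of the layer percolation of \cite{HJJ} has fluctuation exponent below $1/2$. The strategy comes from first passage percolation. We use a martingale, as in \cite{Kesten}, and gain from the smallness of influences, as in \cite{BKS}. We work at the true but unknown fluctuation scale, as in \cite{BSS}, with box-crossing arguments in the style of planar percolation. Section~\ref{sec:block} returns to ARW, using the union bound over boundary fluxes from \cite{JJM,HRS}, and locates the edges. Section~\ref{sec:complete} passes from blocks to sites with the shift estimate of \cite{HRS}.

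\section{ARW Setup}

We use the site-wise construction \cite{Rolla}, counting only jumps. Constants $c,C$ may depend on $\lambda$ and change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$. We often write $\eta(x)=1$ for $\eta(x)=\s$.

\medskip\noindent\textbf{Instruction stacks.}
Each site $x$ carries independent uniform jumps $J_x(1),J_x(2),\ldots\in\{\pm1\}$ and independent Bernoulli \emph{marks} $\xi_x(0),\xi_x(1),\ldots$ of mean $p=\lambda/(1+\lambda)$. In the usual stacks, $\xi_x(k)=1$ says that a sleep instruction lies between the $k$th and $(k+1)$st jumps.

\medskip\noindent\textbf{Topplings and odometer.}
Fix a finite interval $V$ and an active configuration $\sigma\in\Z^V$. A negative value, used only to model sinks, means that the site absorbs that many particles. For $u\in\mathbb N^V$, let $\sigma_u(x)$ be $\sigma(x)$ plus arrivals minus departures when each site $y$ makes its first $u(y)$ jumps. The site $x$ is \emph{unstable} if $\sigma_u(x)>\xi_x(u(x))$, and toppling it increases $u(x)$ by one. An odometer is \emph{legal} if it arises from $0$ by toppling unstable sites, and \emph{stabilizing} if it leaves no site unstable.

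\begin{lemma}[Least action]\label{lem:lap}
If $v$ is legal and $u$ is stabilizing, then $v\le u$.
\end{lemma}
\begin{proof}
If $v\le u$ and $v(x)=u(x)$, then $\sigma_v(x)\le\sigma_u(x)\le\xi_x(u(x))$. So no legal toppling can take $v$ above $u$.
\end{proof}

All maximal legal sequences therefore have the same odometer $u$, the \emph{true} odometer, and $\eta=\sigma_u$. A finite configuration on $\Z$ stabilizes almost surely, with the same outcome as in all large $V$. A mark has to be examined only when its site holds exactly one particle, and unexamined instructions keep their original law. We need three known facts.

\emph{Exact sampling} \cite{LL}. If $\sigma\ge1$ on $V$, then $\eta$ has law $\pi_V$.

\emph{Restriction} \cite[Section 3]{JJM}, \cite[Lemma 4.1]{HRS}. On a subinterval $I$, the true odometer and final configuration are those obtained by stabilizing in $I$, after adding to $\sigma|_I$ all the particles that jump into $I$.

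\emph{Flattening} \cite{Mit}, \cite[Section 3]{HRS}. Start from $n\delta_0$ and topple only sites with at least two particles. This leaves one active particle on each site of an interval $I_n$ of length $n$. Its right endpoint is distributed as the number of descents of a uniform permutation of $n$ letters, so w.o.p.\ it is $n/2+O(n^{1/2+\eps})$. By \cite[Lemma 3.5]{HRS},
\begin{equation}\label{eq:shift}
|\bP_n(\eta(i)=\s)-\bP_n(\eta(i+1)=\s)|\le Cn^{-1/2}\qquad\text{for all }i.
\end{equation}

\section{Adding one particle}\label{sec:mono}

Write $\preceq$ for stochastic domination in the coordinatewise order. Part (a) below was proved for the total number of particles by Forien \cite{Forien}.

\begin{prop}\label{prop:mono}
\textup{(a)} The law of $\eta$ is stochastically increasing in $\sigma\in\Z^V$.
\textup{(b)} If $\sigma\ge0$, the law of $\eta$ conditioned on a given site being visited is dominated by $\pi_V$.
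\end{prop}

\begin{proof}
A \emph{witness} is a random set $\cR$ of legal odometers such that each event $\{v\in\cR\}$ is determined by the $J_x(k)$ with $k\le v(x)$ and the $\xi_x(k)$ with $k<v(x)$. Let $\mathcal M$ be the class of measures $\mu=\bP(\eta\in\cdot\,,\ \cR\ne\emptyset)$, over all $\sigma$ and all witnesses. Let $\sA_y$ be the Markov kernel that adds a particle at $y$ and stabilizes; it is the identity for $y\notin V$. Put $\sB_y=(\sA_{y-1}+\sA_{y+1})/2$. A witness for $\sigma$ is one for $\sigma+\delta_y$, so $\mu\sA_y\in\mathcal M$. We claim that $\mu\preceq\mu\sA_y$.

Fix $y\in V$. For $j=0,1$, let $\cR_j$ consist of the legal $v$ that dominate some element of $\cR$ and have $\sigma_v(y)\ge j$. These are witnesses, with measures $\mu_1\le\mu_0\le\mu$. The measure $\mu-\mu_0$ is carried by $\{\eta(y)<0\}$, and $\mu_0-\mu_1$ by $\{\eta(y)=0\}$.

Let $w_k$ be the odometer obtained by toppling as long as possible with at most $k$ topplings at $y$. It dominates every legal $v$ with $v(y)\le k$. Computing $w_0,w_1,\ldots$ in turn, stop at the first $k$ for which some $v\in\cR_1$ has $v(y)=k$. At that moment $y$ holds at least one particle and $\xi_y(k)$ is unexamined. So $\mu_1$ is a mixture of stabilizations of configurations with an active particle at $y$. A further particle at $y$ may then jump at once, which gives $\mu_1\sA_y=\mu_1\sB_y$.

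Let $f$ be bounded and increasing. Then $\sA_yf\ge f$ where $\eta(y)<0$, and $\sA_yf\ge pf+(1-p)\sB_yf$ where $\eta(y)=0$. Hence
\[
\mu(\sA_yf-f)\ge(1-p)\,\mu_0(\sB_yf-f)+p\,\mu_1(\sB_yf-f).
\]
So $y\mapsto\inf_{\mu\in\mathcal M}\mu(\sA_yf-f)$ is bounded, superharmonic on $V$, and zero outside $V$. It is therefore nonnegative, which proves the claim.

Taking $\cR=\{0\}$ gives (a). For (b), let $\cR$ consist of the legal odometers with a particle at the given site, apply the claim once at each $y\in V$, and use exact sampling.
\end{proof}

Letting $\sigma\to-\infty$ off a subinterval $W$ shows that $\pi_W\preceq\pi_V|_W$. We define $\alpha$ as the increasing limit of $\pi_V$ as $V\uparrow\Z$. It does not depend on the exhaustion, so it is shift invariant. By (b), $\bP_n\preceq\alpha$, also after conditioning on a given site being visited.

\section{Layer percolation at its own scale}\label{sec:layer}

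\subsection{Paths}
The following is a two-sided form of the layer percolation of \cite{HJJ}. Its relation to ARW is explained in Section~\ref{sec:block}.

For each $x\ge1$, \emph{layer} $x$ is an i.i.d.\ sequence of \emph{packets} indexed by $l\in\Z$. A packet consists of a number $g_x(l)$, equal to $j\ge0$ with probability $2^{-j-1}$, and Bernoulli$(p)$ marks $\xi_x(l,j)$ for $0\le j\le g_x(l)$. Set $\Gamma_x(0)=0$ and $\Gamma_x(l+1)=\Gamma_x(l)+g_x(l)$. Fix integer \emph{offsets} $\beta_x$.

A \emph{point} at time $x$ is a pair $(t,m)\in\Z^2$, its \emph{height} and \emph{mass}. A \emph{trajectory} is a sequence of points at consecutive times with
\[
t_x=\Gamma_x(l_x)+j_x,\qquad l_x=t_{x-1}+m_{x-1}-\beta_{x-1},\qquad 0\le j_x\le g_x(l_x).
\]
It is a \emph{path} if also $m_x\le m_{x-1}+\xi_x(l_x,j_x)$. A path from $(t,m)$ may begin at any $(t,m')$ with $m'\le m$. A \emph{line} is a sequence $v_x=\Gamma_x(v_{x-1}+k_{x-1})$, where the integer \emph{slopes} $k_x$ are deterministic. We use three elementary properties.

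\emph{Recentering.} Reindex layer $x$ by $l-v_{x-1}-k_{x-1}$. Since this shift depends only on earlier layers, the packets are again i.i.d. Subtracting $v$ from all heights gives the same model with offsets $\beta+k$. In particular, the law of the set of mass increment sequences of paths from a given point depends on neither the point, its time, nor the offsets.

\emph{Strips.} Lines of a common constant slope, started at the same time, cut the packets into \emph{strips}. A strip is a marked Galton--Watson forest, and distinct strips are independent. Paths confined to consecutive strips are determined by those strips, when heights are measured from a bounding line.

\emph{Switching.} Suppose that one path starts weakly below another and ends strictly above it. Then some path follows the first and afterwards the second, with masses between theirs. Indeed, at the last time $x$ with $t_x\le t'_x$ we have $l_{x+1}\ge l'_{x+1}$, so we may lower $m_x$ to $m'_x+t'_x-t_x$ and continue along the second path.

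Let $Y_r\in[0,r]$ be the largest gain in mass over $r$ steps from a given point. By recentering, $\bE Y_r$ is superadditive. Put $\rho=\lim\bE Y_r/r$ and $X_r=Y_r-\rho r$, so that
\begin{equation}\label{eq:mean}
\bE X_r\le0,\qquad \bE X_r=o(r).
\end{equation}
From now on $\beta_x=\lfloor\rho x\rfloor$, and we write points as $(t,\phi)$, where $\phi=m-\rho x$ is the \emph{level}. Thus $l_x=t_{x-1}+\lceil\phi_{x-1}\rceil$. Along a path, the level may drop freely and rises by at most $1$ per step. Recentering along a line of constant slope $k$ lowers all levels by $k$. We round heights and levels to admissible values without comment, since all our tolerances will exceed a large constant.

The first lemma says that the level of a trajectory is essentially its slope.

\begin{lemma}[Straightness]\label{lem:straight}
Let $r,h,L\ge1$. The following holds on an event of probability at least $1-CL^4e^{-ch/L^3}$ determined by the first $r$ layers. Let a trajectory go from height $t$ at time $x$ to height $t'$ at time $y$, where $0\le x\le y\le r$ and $\min(|t|,|t'|)\le Lrh$, and let $|a|\le Lh$. If its levels are at most $a$, then $t'-t\le a(y-x)+rh/L$. If they are at least $a$, then $t'-t\ge a(y-x)-rh/L$.
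\end{lemma}

\begin{proof}
We may assume $h\ge10L$. Take a line with $|v_0|\le5Lrh$ and constant slope $|k|\le2Lh$. Up to sign, $v_x-v_{x-1}-k$ is a sum of $|v_{x-1}+k|$ centered geometric variables. At most $CLr^2h$ of these are used before $|v_x-v_0-kx|$ exceeds $rh/(10L)$. By the exponential martingale bound, this happens by time $r$ with probability at most $2e^{-ch/L^3}$.

Exclude it for a grid of $O(L^4)$ lines, with starting heights spaced by $rh/(10L)$ and slopes spaced by $h/(10L)$. A trajectory with levels at most $k-1$ cannot cross a line of slope $k$ upward, and one with levels at least $k$ cannot cross it downward. Compare with the nearest suitable grid line.
\end{proof}

\subsection{Boxes}
Let $I$ be a time interval of length $r$, and take a line of constant slope $k$ started at its beginning. The associated \emph{$(r,h)$-box} consists of the points at times in $I$ with level within $h$ of $k$ and height within $rh$ of the line. Under straightness, the region $\{|t|\le Lrh,\ |\phi|\le Lh\}$ is covered by $O(L^2)$ boxes with fixed starting data. We call this \emph{covering}. For constant $L$, straightness and covering fail with probability at most $Ce^{-ch}$.

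A \emph{climb of size $h$} is a path that never goes below its initial level and ends at least $h$ above it. If the level of a path rises by $h$ between two times, the path contains such a climb. Let $p_1(r,h)$ be the supremum, over $(r,h)$-boxes, of the probability that some point of the box begins a climb of size $h$ during $I$.

\begin{lemma}\label{lem:tail}
There is $\eps_0>0$ such that, if $h_0$ exceeds a large constant and $p_1(r,h_0)\le\eps_0$, then $p_1(r,h)\le Ce^{-h/h_0}$ for all $h$.
\end{lemma}

\begin{proof}
A climb of size $2h+1$ contains two successive climbs of size $h$. By straightness and covering, they begin in two of a bounded number of $(r,h)$-boxes. For a fixed pair of boxes, stop at the first time a climb from the first has been completed. The rest of the second box lies in a box started at that time. Hence
\[
p_1(r,2h+1)\le C_1p_1(r,h)^2+C_1e^{-ch}.
\]
Put $h_{j+1}=2h_j+1$ and $\eps_0=e^{-4}/(2C_1)$. For large $h_0$, induction gives $2C_1p_1(r,h_j)\le e^{-4\cdot2^j}$. Covering handles the intermediate values of $h$.
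\end{proof}

Let $s(1)$ be a large constant. For $r=2,4,8,\ldots$, let $s(r)$ be the first term $h$ of the sequence $2^j\cdot2^{2/5}s(r/2)$, $j\ge0$, with $p_1(r,h)\le\eps_0$. Call $r$ \emph{sharp} if this term has $j\ge1$. In that case $p_1(r,s(r)/2)>\eps_0$. Arguments of $s$ are always powers of two. Lemma~\ref{lem:tail} and covering give
\begin{equation}\label{eq:double}
p_1(r,h)\le Ce^{-h/s(r)},\qquad 2^{2/5}s(r)\le s(2r)\le Cs(r).
\end{equation}
The scale $s(r)$ is defined through upward deviations. We next show that it controls downward ones too.

\begin{lemma}\label{lem:cross}
There are constants $j_0,c>0$ such that, with $s=s(r)$ and with probability at least $c$, some path of length $r$ starts with $|t|\le rs$ and has $|\phi|\le j_0s$ throughout.
\end{lemma}

\begin{proof}
Call this probability $\kappa$. A \emph{cell} is a set $\{|t-t_0|\le rs,\ |\phi-\phi_0|\le s\}$ at a fixed time. A path of length $r$ from the cell has \emph{type} $j$ if $j$ is the least positive integer with $|\phi-\phi_0|\le js$ throughout. Let $V_j\le(j+1)s$ be the largest level gain of such a path, with $V_j=-\infty$ if there is none.

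These paths end between two lines whose distance is a critical branching process with immigration $O(js)$. So their endpoints are covered by $N_j$ cells, determined by the $r$ layers crossed, with $\bE N_j^2\le Cj^4$.

For $j\ge10$, a path of type $j$ with gain above $-js/2$ contains a climb of size $js/4$. By \eqref{eq:double} and covering, such a path exists with probability at most $Ce^{-j/4}$. Thus $\bE e^{V_j/(10s)}\le Ce^{-j/20}$. By Cauchy--Schwarz, for a large constant $j_0$,
\[
\sum_j\bE\bigl[N_je^{V_j/(20s)}\bigr]\le\tfrac14+C\sqrt\kappa .
\]
If the right side were at most $1/2$, iteration over $k$ blocks would give $\bE e^{X_{kr}/(20s)}\le2^{-k}$. By Jensen's inequality, this contradicts \eqref{eq:mean}.
\end{proof}

A point at a time in $I$ is \emph{$h$-regular in $I$} if it begins no climb of size $h$ during $I$, and there are a path from it to the end of $I$ and a path from the beginning of $I$ to it, with levels within $h$ of its own. We call these paths its forward and backward \emph{arcs}.

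\begin{lemma}\label{lem:reg}
With probability at least $1-Ce^{-ch/s(r)}$, every point of a given $(r,h)$-box is $h$-regular in $I$.
\end{lemma}

\begin{proof}
Climbs are handled by \eqref{eq:double}. Let $p_2(r,h)$ be the largest probability that an arc is missing. Put $N=2^{25}$ and assume $h\ge Cs(r)$. If $r<N$ and $h\ge N$, then paths of constant mass are arcs. For $r\ge N$ we show
\begin{equation}\label{eq:rec}
p_2(r,h)\le Cp_2(r/N,h/100)+Ce^{-ch/s(r)}.
\end{equation}
Since $s(r/N)\le s(r)/1000$, iterating \eqref{eq:rec} proves the lemma.

Recenter the box, and put $w=rh/(100N)$. By Lemma~\ref{lem:cross} and straightness, a strip of slope $k$ and initial width $Crs(r)$ contains, with probability at least $c$, a path across $I$ with levels within $j_0s(r)+1$ of $k$. Strips are independent, so such a \emph{crossing} starts in a given height interval of length $w$ except with probability $Ce^{-ch/s(r)}$. We require this for a bounded grid of intervals and slopes. We also require straightness with error $w$, and arcs of tolerance $h/100$ in each of the $N$ consecutive subintervals of $I$, for all points with $|t|\le10rh$ and $|\phi|\le10h$. These requirements fail with probability at most the right side of \eqref{eq:rec}.

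Let $(t,\phi)$ be a point of the box at time $x$. Two short arcs give a path from it with levels within $h/50$ of $\phi$, which either reaches the end of $I$ or has length at least $r/N$. In the second case, choose a crossing with levels within $h/10$ of $\phi-h/2$ and height in $(t,t+10w]$ at time $x$. The short path overtakes it within $r/N$ steps, and switching gives a forward arc. For the backward arc, use a crossing with levels near $\phi+h/2$ and height in $(t,t+10w]$ at time $x$. It overtakes the short backward path during the preceding $r/N$ steps.
\end{proof}

\begin{lemma}\label{lem:sharp}
There are constants $N_1,c_1>0$ with the following property. For each large sharp $r$ there is a multiple $T\le r$ of $r/N_1$ such that, with probability at least $c_1$, a given point has a path of length $T$ that gains at least $s(r)/4$ in level and stays within $s(r)$ of its initial level.
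\end{lemma}

\begin{proof}
Put $h=s(r)/2$, $h'=h/100$ and $r'=r/N_1$, where $N_1$ is a large power of two. Recenter a box in which a climb of size $h$ begins with probability above $\eps_0$. Since $s(r')\le N_1^{-2/5}s(r)$, the following hold with probability at least $1-\eps_0/2$. Straightness holds with error $r'h'/10$, and all points with $|t|\le5rh$ and $|\phi|\le3h$ are $h'$-regular in each interval $[ir',(i+1)r']$.

On this event, take such a climb from level $\phi_0$, stopped once it has gained $h$. Let $y<y'$ be the first and last multiples of $r'$ in its time span. Its level is at most $\phi_0+2h'$ during $[y,y+r']$, and at least $\phi_0+h-h'$ at time $y'$. From a grid with spacings $r'h'$ and $h'$, choose a point at time $y$ that is at most $r'h'$ below the climb and has level in $[\phi_0+5h',\phi_0+6h']$. Its forward arc overtakes the climb by time $y+r'$. Switching gives a path of the required kind, with $T=y'-y$. There are boundedly many choices of grid point, $y$ and $y'$, so one of them works with probability at least $c_1$.
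\end{proof}

\section{Fluctuations below the square root}\label{sec:var}

\begin{prop}\label{prop:power}
There is $a_0<1/2$ such that $s(r)\le Cr^{a_0}$ for all $r$.
\end{prop}

Let $K$ be a large power of $2^{100}$. Let $d$ be a power of two, large depending on $K$, such that $Kd$ is sharp. Constants in this section depend on neither $K$ nor $d$. We will show that
\begin{equation}\label{eq:goal}
s(Kd)\le\tfrac12\sqrt K\,s(d).
\end{equation}
Since $s(r)=2^{2/5}s(r/2)$ when $r$ is not sharp, the proposition then follows by induction on $r$, with $K^{a_0}=\sqrt K/2$.

Put $h(r)=s(r)\log^2K$, $H=h(Kd)\le K^Cs(d)$ and $d'=d/K^{10}$. Let $T$ be given by Lemma~\ref{lem:sharp} for $r=Kd$; it is a multiple of $d$. Let $X_T$ refer to paths from $(0,0)$ at time $0$. A bar denotes truncation to $[-3H,3H]$. By \eqref{eq:mean} and Lemma~\ref{lem:reg}, $\bE\bar X_T\le s(d)$. So Lemma~\ref{lem:sharp} gives
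\begin{equation}\label{eq:lower}
s(Kd)^2\le C\Var\bar X_T.
\end{equation}

\subsection{A martingale}
Let $\cW_j$ be the set of points at times in $[0,T]$ with $|\phi|\le2^jKH$ and $|t|\le3\cdot2^jK^2dH$. Let $\cG$ be the event that, for every $j\ge0$:
\begin{enumerate}
\item[(i)] the inequalities of Lemma~\ref{lem:straight} hold throughout $\cW_j$ with error $2^jd's(d')/100$;
\item[(ii)] for $d'\le r\le Kd$, each point of $\cW_j$ is $2^jh(r)$-regular in every subinterval of $[0,T]$ of length at most $r$ containing its time.
\end{enumerate}
Lemma~\ref{lem:straight} with $L=K^C$, Lemma~\ref{lem:reg} and covering give $\bP(\cG^c)\le e^{-c\log^2K}$.

On $\cG$, consider a path that starts with $|t|\le K^2dH$ and level at most $10H$, and ends with level at least $-10H$. Allow it one upward jump in level of size at most $3H$. Such a path stays in $\cW_0$. Indeed, let $j\ge0$ be least such that its levels are at most $2^jKH$ in absolute value. The path lies in $\cW_j$ by (i), so by (ii) its levels are at most $13H+2^{j+1}H$ in absolute value. This forces $j=0$.

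Let $\cF_x$ be generated by the first $x$ layers. Let $f_x(t)$ be the highest level reachable from the origin at time $x$ and height $t$, or $-\infty$ if there is none. Let $\psi_x(t)$ be the lowest level at time $x$ and height $t$ from which the level $\phi^\circ=\lfloor\rho T\rfloor-\rho T$ can be reached at time $T$. It depends only on the later layers. Replacing $\phi^\circ$ by $\phi^\circ+k$ replaces $\psi_x$ by $\psi_x+k$ in law, by recentering. Consequently, given $\cF_x$, the variable $X_T$ has the same law as
\[
\Lambda_x=\phi^\circ+\sup_t\bigl(f_x(t)-\psi_x(t)\bigr).
\]
Thus $M_x=\bE[\bar X_T\mid\cF_x]=\bE[\bar\Lambda_x\mid\cF_x]$.

On $\cG$, the forward arcs and the previous confinement give $|\psi_x(t)|\le2H$ for $|t|\le K^2dH$, and $\Lambda_x\ge-3H+1$. Let $\hat t$ be the smallest maximizer, and call a chosen path from the origin to $(\hat t,f_x(\hat t))$ the \emph{optimal path}. By confinement, its levels are within $6H$ of $0$, and $|\hat t|\le7KdH$.

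\begin{lemma}\label{lem:compare}
Let $\omega,\omega'$ be two environments in $\cG$, let $d'\le r\le Kd$, and write $h=h(r)$.

\textup{(a)} Suppose that they agree after time $x+r\le T$. If $|t|\le K^2dH/2$ and $4rh\le t-t'\le10rh$, then $\psi'_x(t')\le\psi_x(t)+14h$.

\textup{(b)} Suppose that they agree after time $x$, a positive multiple of $d$, and that $r\le d$. If the point of the optimal path of $\omega$ at time $x-r$ is reachable in $\omega'$ after a change of height by at most $rh/2$, then $\Lambda'_x\ge\Lambda_x-24h$.
\end{lemma}

\begin{proof}
If a path in $\cW_0$ goes from $(t_0,\phi_0)$ to $(t_1,\phi_1)$ in $r$ steps, then by (i) and (ii) its average slope $a=(t_1-t_0)/r$ satisfies
\begin{equation}\label{eq:slope}
\phi_1-2h\le a\le\phi_0+2h .
\end{equation}
For (a), apply this to the first $r$ steps of a path attaining $\psi_x(t)$, and write $t'=t-\kappa rh$. In $\omega'$, the backward arc of $(t_1,a+2h)$ starts above height $t'$. The forward arc of $(t',a+(\kappa+2)h)$ ends above height $t_1$. Switching joins these two points, which proves (a).

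For (b), apply \eqref{eq:slope} to the last $r$ steps of the optimal path. In $\omega'$, lower the displaced point to level $a-7h$ and follow its forward arc. This ends between $4rh$ and $10rh$ below $\hat t$, at level at least $f_x(\hat t)-10h$. Now use (a), or the constancy of $\psi_T$ if $x=T$.
\end{proof}

Resampling the layers between times $x-d$ and $x$ and applying (b) with $r=d$ gives
\begin{equation}\label{eq:crude}
\bE(M_x-M_{x-d})^2\le Ch(d)^2+CH^2\bP(\cG^c)\le Ch(d)^2 .
\end{equation}
By \eqref{eq:lower}, $s(Kd)\le C\sqrt K\log^2K\,s(d)$. Apply this with one fixed large $K$ at all large sharp scales. Induction on $R$ and \eqref{eq:double} then yield
\begin{equation}\label{eq:reg}
(R/r)^{0.4}s(r)\le s(R)\le C(R/r)^{0.51}s(r)\qquad\text{for all }r\le R.
\end{equation}

To improve \eqref{eq:crude}, we show that $\hat t$ is hard to predict from $\cF_x$. Fix a multiple $x$ of $d$ with $K^{0.95}d\le x\le T-K^{0.95}d$.

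\subsection{Competitors}
The past offers alternatives to every relevant point, at most scales.

\begin{lemma}\label{lem:rivals}
For each $\delta>0$ there is $B$ such that, with probability at least $1-2/K$, the following holds for every reachable point $(t,\phi)$ at time $x$ with $|\phi|\le6H$ and $|t|\le8KdH$. For all but $\delta\log K$ of the powers of two $r\in[K^{1/2}d,K^{0.95}d]$, and for every $b\in[Bs(r),2H]$, there is $\tau\in[rb/2,2rb]$ with $f_x(t-\tau)\ge\phi-3b$.
\end{lemma}

\begin{proof}
Put $r_j=2^jK^{1/2}d$, $I_0=[x-r_0,x]$, and $I_j=[x-r_j,x-r_{j-1}]$ for $j\ge1$. Fix a point $(t^0,\phi^0)$ from a grid with spacings $ds(d)$ and $s(d)$; only $K^C$ grid points are needed. For a point $z=(t',\phi')$ at time $y$, put
\[
|z|_j=\max\bigl(|\phi'-\phi^0|,\ |t'-t^0+(x-y)\phi^0|/r_j\bigr).
\]
Let $Z_j$ be the least positive integer $Z$ such that each $z\in\cW_0$ with time in $I_j$ is $Zs(r_j)\log(2+|z|_j/s(r_j))$-regular in $I_j$. Set $Z_j=1$ instead if (i) fails in $\cW_0$ during $I_j$.

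The $Z_j$ are independent. Lemma~\ref{lem:reg} and covering give $\bP(Z_j>y)\le\sum_{i\ge0}C4^ie^{-cy(i+1)}$, so $\bE e^{cZ_j}\le C$. Hence, with probability at least $1-1/K$, we have $\sum_jZ_j\le C\log K$ for all grid points at once. Assume this and $\cG$, and take the grid point nearest to $(t,\phi)$.

Call $j$ \emph{tame} if $Z_{j-i}\le B_1(i+1)^2$ for $0\le i\le j$. At most $\sum_iC\log K/(B_1(i+1)^2)$ indices are not tame, which is at most $\delta\log K$ for large $B_1$. Let $j$ be tame, $r=r_j$, and $Bs(r)\le b\le20H$. On the region $\{|z|_j\le10b\}$, the tolerances of $I_0,\ldots,I_j$ sum to at most
\[
\sum_iB_1(i+1)^2s(r_{j-i})\log\Bigl(2+\frac{10\cdot2^ib}{s(r_{j-i})}\Bigr)\le CB_1s(r)\log\Bigl(2+\frac b{s(r)}\Bigr)\le\frac b{100},
\]
if $B$ is large. So during $[x-r,x]$, no path in this region rises by more than $b/100$. Also, concatenating arcs, each point with $|z|_j\le5b$ has a path to time $x$ with levels within $b/100$ of its own.

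Now let $b\le2H$ and take a path from the origin to $(t,\phi)$. Its level is at least $\phi-b$ during $[x-r,x]$. Otherwise, consider its portion after the last time below $\phi-b$, and let $b'\in[b,20H]$ be the largest deviation of the level from $\phi$ there. This portion lies in $\{|z|_j\le10b'\}$ and rises by at least $b'-1$, which is impossible.

Let $t_y$ be the height of the path, and put $D(y)=t-t_y-(x-y)(\phi-2b)$. By (i), $D(x)=0$, $D(x-r)\ge0.99rb$, and the steps of $D$ are much smaller than $rb$. Choose $y$ with $D(y)\in[0.9rb,1.1rb]$. Lower the level to $\phi-2b$ at time $y$ and follow the arcs to time $x$. This ends at a point of the required kind.
\end{proof}

The future gives one of these competitors a chance to win.

\begin{lemma}\label{lem:trap}
For each $B$ there are $c_2>0$ and a power $k$ of $16$ with the following property. Let $r_*$ be sharp, let $r=k^{7/4}r_*\in[d,K^{0.95}d]$, and let $|t_0|\le10KdH$. Fix $\tau(b)\in[rb/4,4rb]$ for each $b\in[Bs(r),2H]$. There is an event $\cS$, determined by the layers after time $x$, that has conditional probability at least $c_2$ given the layers after time $x+r$, and such that on $\cS\cap\cG$,
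\[
\psi_x(t_0-\tau(b))\le\psi_x(t_0)-5b\qquad\text{for some }b.
\]
\end{lemma}

\begin{proof}
We may enlarge $B$, and we choose $k$ large after $B$. Measure times from $x$ and heights from $t_0$. Condition on the layers after time $r$. We may assume $|\psi_r(ra)|\le2H$ for $|a|\le10H$, since otherwise $\cG$ fails. For such $a$, put
\[
b(a)=\max\bigl(Bs(r),\,100(\psi_r(ra)-a)\bigr).
\]
Let $a$ minimize $a+b(a)\cdot20$, and write $b=b(a)$, $\nu=a+20b$ and $G=100Bs(r)$. Testing the value $2H$ shows $\nu\le22H$, so $b\le2H$. We arrange that
\begin{equation}\label{eq:two}
\psi_0(-\tau(b))\le\nu-5b-G\qquad\text{and}\qquad\psi_0(0)\ge\nu-G .
\end{equation}
The error in (i) is at most $K^{-10}rs(r)$, and is absorbed in the constants below.

\emph{The first inequality.} By \eqref{eq:reg}, $k^{0.7}s(r_*)\le s(r)\le Ck^{0.9}s(r_*)$. Concatenate $k$ paths from Lemma~\ref{lem:sharp} at scale $r_*$, starting from $(-\tau(b),\nu-5b-G)$. With probability at least $c_1^k$ this gives a path, the \emph{boost}, of a fixed length $\ell\le kr_*=k^{-3/4}r$. Its levels are within $ks(r_*)$ of the initial one, and it gains at least $ks(r_*)/4\ge G$. So it ends at level at least $a+15b$, and at a height within $Ck^{-0.45}rb$ of $\ell a-\tau(b)$.

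Lower its final level to $a+15b$. Suppose that this point and the point $(ra,a+b/100)$ at time $r$ are both $(b/100)$-regular in $[\ell,r]$. Given the first $\ell$ layers, this has probability at least $0.8$ for large $B$. The forward arc of the first point starts below the backward arc of the second and ends above it. Since $a+b/100\ge\psi_r(ra)$, switching gives the first inequality in \eqref{eq:two}.

\emph{The second inequality.} Suppose that it fails, and follow a path attaining $\psi_0(0)$ up to time $r$. Stop early if the level reaches $\nu-G/2$. Let $\nu-D$ be the lowest level seen, so that $G\le D\le30H$. If we stopped early, the path contains a climb of size $D/2$.

Otherwise it ends at some $(r\tilde a,\tilde\phi)$ with $\tilde\phi\ge\psi_r(r\tilde a)$. Up to the error in (i), $\nu-D\le\tilde a\le\nu-G/2$. Minimality gives $b(\tilde a)\ge(\nu-\tilde a)/20>Bs(r)$, so $\tilde\phi-\tilde a\ge(\nu-\tilde a)/2000$. Then $\tilde\phi-(\nu-D)\ge D/3000$.

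In either case there is a climb of size $D/6000$ during $[0,\ell]$ or during $[\ell,r]$, starting at a time $y$ from a point with
\[
|\phi-\nu|\le D,\qquad |t-\nu y|\le2D\max(y,kr_*).
\]
Call such a climb \emph{$D$-bad}. It suffices to exclude these for all $D\in[G,30H]$.

\emph{The probability.} We use \eqref{eq:double}, covering, and a dyadic sum over $D$. For large $B$, a bad climb occurs during $[\ell,r]$ with probability at most $0.1$, independently of the first $\ell$ layers. The same bound holds during $[0,\ell]$. Put $D_1=k^{3/4}b/100$. Since $b\ge k^{0.3}s(kr_*)$, a $D$-bad climb with $D\ge D_1$ occurs during $[0,\ell]$ with probability at most $C\exp(-ck^{1.05})$.

Draw the line of slope $\nu$ from height $-rb/8$ at time $0$. Under straightness, the boost uses only packets below this line, and $D$-bad climbs during $[0,\ell]$ with $D\le D_1$ use only packets above it. The two sides are independent. So the event $\cS$ that all our requirements are met has probability at least
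\[
0.7\bigl(0.9\,c_1^k-Ce^{-ck^{1.05}}\bigr)-o(1)\qquad\text{as }d\to\infty .
\]
This is bounded below once $k$ is a large constant.
\end{proof}

\subsection{The improved variance bound}
Suppose, for a contradiction, that \eqref{eq:goal} fails. By \eqref{eq:reg}, $s(K^{0.9}d)/s(K^{0.6}d)\ge cK^{0.143}$. Without sharp scales this ratio would be $K^{0.12}$, and each sharp scale contributes a bounded factor. Hence there are at least $c_0\log K$ sharp scales in $[K^{0.6}d,K^{0.9}d]$, for a constant $c_0>0$. Take $B$ from Lemma~\ref{lem:rivals} with $\delta=c_0/2$, and then $k$ and $c_2$ from Lemma~\ref{lem:trap}.

Put $w=100dH\le K^{0.6}ds(d)$, and $\mu(J)=\bP(\cG,\ \hat t\in J\mid\cF_x)$.

\begin{lemma}\label{lem:atom}
With the supremum over intervals $J$ of length $3w$,
\[
\bE\sup_J\mu(J)\le C\exp(-c\log K/\log\log K).
\]
\end{lemma}

\begin{proof}
Condition on $\cF_x$, and assume the conclusion of Lemma~\ref{lem:rivals}. Let $t^*$ maximize $f_x$ on $J$. If $\mu(J)>0$, the lemma applies to $(t^*,f_x(t^*))$. So we can choose scales $R_1>\dots>R_N\ge K^{0.6}d$, with successive ratios at least $\log^{10}K$ and $N\ge c\log K/\log\log K$, such that each is $k^{7/4}$ times a sharp scale and none is exceptional in Lemma~\ref{lem:rivals}. Put $R_{N+1}=K^{1/2}d$.

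Fix $i\le N$, and write $r=R_i$, $\ell=R_{i+1}$ and $h=h(\ell)$. Then $3w\le\ell h$ and $h\le s(r)/\log^2K$. Obtain $\omega^i$ by independently resampling the layers between times $x$ and $x+\ell$. Let $\tau_b$ be the depths given by Lemma~\ref{lem:rivals} at scale $r$. Let $\cS_i$ be the event of Lemma~\ref{lem:trap} for $\omega^i$, with $t_0=t^*-5\ell h$ and $\tau(b)=\tau_b-10\ell h$.

Suppose that $\cS_i$ occurs, that $\omega,\omega^i\in\cG$, and that $\hat t\in J$. Two applications of Lemma~\ref{lem:compare}(a) give, for some $b\ge Bs(r)$,
\[
\psi_x(t^*-\tau_b)\le\psi^i_x(t_0-\tau(b))+14h\le\psi^i_x(t_0)-5b+14h\le\psi_x(\hat t)-5b+28h .
\]
Since $f_x(t^*-\tau_b)\ge f_x(\hat t)-3b$, the height $t^*-\tau_b$ does strictly better than $\hat t$. This is a contradiction.

The events $\cS_1,\ldots,\cS_{i-1}$ depend only on the layers after time $x+R_i$ and on their own resampled layers. Given them, $\cS_i$ has probability at least $c_2$. Therefore $\mu(J)\le(1-c_2)^N+N\,\bP(\cG^c\mid\cF_x)$. Take the supremum over $J$ and then expectations.
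\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:power}]
Cut the layers between times $x-d$ and $x$ into strips, using the lines of slope $0$ started at heights $iw$, $|i|\le K$. This gives $2K+2$ independent pieces, two of them unbounded. Let $J_i=[(i-1)w,(i+2)w]$ for the strip starting on $[iw,(i+1)w]$, and $J_i=\emptyset$ for the unbounded pieces.

Resample piece $i$, and suppose that both environments lie in $\cG$. Lemma~\ref{lem:compare}(b) with $r=d$ shows that $\Lambda_x$ falls by at most $24h(d)$. If $\hat t\notin J_i$, the optimal path stays on one side of the piece. The same packets then give a path with the same levels in the new environment. Its heights are displaced as much as a bounding line of the piece, which is at most $d's(d')/50$ by (i). So Lemma~\ref{lem:compare}(b) with $r=d'$ shows that $\Lambda_x$ falls by at most $24h(d')\le s(d)/K$.

Average over the later layers and apply the Efron--Stein inequality. Since $\sum_i\mu(J_i)\le4$,
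\[
\bE(M_x-M_{x-d})^2\le Ch(d)^2\,\bE\sup_J\mu(J)+Cs(d)^2/K+CKH^2\bP(\cG^c).
\]
By Lemma~\ref{lem:atom}, this is $o(s(d)^2)$ as $K\to\infty$. The $O(K^{0.95})$ blocks near the ends of $[0,T]$ are covered by \eqref{eq:crude}. Hence $\Var\bar X_T=o(K)s(d)^2$. By \eqref{eq:lower}, \eqref{eq:goal} holds after all when $K$ is large.
\end{proof}

\section{Block averages up to the edge}\label{sec:block}

Fix $\chi\in(a_0,1/2)$ with $\chi\ge2/5$.

\begin{lemma}\label{lem:S}
We have $\rho=\rho_c$, and $|S_n-\rho_cn|\le Cn^\chi$ w.o.p.
\end{lemma}

\begin{proof}
Stabilize one particle per site of $\ii{1,n}$. For $l\ge0$, let packet $l$ of layer $x$ record the right jumps between the $l$th and $(l+1)$st left jumps at $x$, along with the marks at the corresponding odometer values. Add independent packets for $l<0$, and use the offsets $\beta_x=x$.

Given an odometer $u$, let $l_x$ and $t_x$ count its left and right jumps at $x$. Set $t_0=l_{n+1}=0$ and $m_x=l_{x+1}-t_x+x$. Then $m_x-m_{x-1}=\sigma_u(x)$. So the true odometer is a path from $(0,m_0)$, where $m_0\in\ii{0,n}$ counts the particles exiting on the left.

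Conversely, take a path from $(0,m_0')$ with $l_{n+1}=t_n+m_n-n\ge0$. All its $l_x$ are nonnegative: at a first negative one we would have $m_{x-1}-(x-1)<0$, and since $m_y-y$ is nonincreasing, all later ones would be negative. It therefore defines a stabilizing odometer, and $m_0\le m_0'$ by Lemma~\ref{lem:lap}.

Put $h=n^\chi$. The true odometer is at most $n^4$ w.o.p., by comparison with free random walks. By \eqref{eq:double}, Proposition~\ref{prop:power} and a union bound over points, w.o.p.\ the true path contains no climb of size $h$. Hence $S_n\le\rho n+h$.

For each of the $n+1$ possible values of $m_0$, recenter along the line from height $0$ with slopes $m_0+\lfloor\rho x\rfloor-x$. W.o.p., in all these frames, straightness holds with error $nh/100$, and $(0,-2h)$ has a forward arc of tolerance $h$. In the correct frame the true path starts at $(0,0)$, and its levels are below $h$. Suppose that its level at time $\lfloor n/2\rfloor$ is at most $-20h$. Then it ends with level at most $-19h$ and height at most $-8nh$. The arc ends with a larger height and a larger level, so it has $l_{n+1}>0$. But it starts with a smaller mass, a contradiction.

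Thus the left half holds at least $\rho\lfloor n/2\rfloor-20h$ particles w.o.p. By symmetry, so does the right half. Finally, $\rho=\rho_c$ because $\bE S_n/n\to\rho_c$ by \cite{HJJ}.
\end{proof}

The next lemma uses the trap procedure of Rolla and Sidoravicius \cite{RS}.

\begin{lemma}\label{lem:range}
Place $a\ge1$ particles at site $1$, with a sink at $0$. If $L\ge C\sqrt a$, then site $L$ is visited with probability at most $e^{-cL}$. Also, $\cA_n\subset\ii{-Cn,Cn}$ w.o.p.
\end{lemma}

\begin{proof}
Start a barrier at $L$. For each particle in turn, read jumps until its walk hits $0$ or the barrier. If it hits the barrier, inspect the marks just before its last departures from the sites left of the barrier, going from right to left. Stop the particle at the first mark equal to $1$, and move the barrier to that site. The discarded instructions lie at or beyond the new barrier, so later particles do not meet them. If this succeeds for all particles, it gives a stabilizing odometer that sends no particle to $L$.

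While the barrier is beyond $L/2$, each particle hits it with probability at most $2/L$, and then moves it by an independent geometric amount. By exponential moments, the barrier passes $L/2$ with probability at most $\exp(2a/L-cL)$. Lemma~\ref{lem:lap} gives the first claim. For the second, use two barriers started at $\pm Cn$; together they move by a sum of $n$ geometric variables.
\end{proof}

Now stabilize $n\delta_0$ by always toppling the leftmost unstable site, and let $\mathcal N$ be the number of jumps. Let $U_k$ be the sum of the positions after $k$ jumps, continued independently after $\mathcal N$. It is a simple random walk. If $Q_k$ is the sum of the squared positions, then $Q_k-k$ is a martingale up to time $\mathcal N$. Its increments are $O(n)$, and $Q_k=O(n^3)$, as long as the particles stay in $\ii{-Cn,Cn}$. By Azuma's inequality, for each $\eps>0$, w.o.p.
\begin{equation}\label{eq:moments}
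\mathcal N\le Cn^3,\qquad\sum_xx\,\eta(x)=U_{\mathcal N},\qquad\sum_xx^2\eta(x)=\mathcal N+O(n^{5/2+\eps}).
\end{equation}

\begin{lemma}\label{lem:blocks}
For each $\eps>0$, w.o.p.\ under $\bP_n$, every interval $I$ satisfies
\[
\Bigl|\sum_{x\in I}\eta(x)-\rho_c|I\cap\cA_n|\Bigr|\le Cn^\eps|I|^\chi .
\]
\end{lemma}

\begin{proof}
Put $\delta=\eps/4$. Consider an empty interval of length $\ell\le Cn$, with $a\ge n^{2\delta}\ell^2$ particles added at its left end and $b$ at its right end. Release the $a$ particles one at a time, each walking until it finds an empty site or exits. Until the interval is full, each fills a site with probability at least $1/\ell$. So the interval fills w.o.p., and exact sampling applies. By Lemma~\ref{lem:S}, the final count is then w.o.p.\ within $n^\delta+C\ell^\chi$ of $\rho_c\ell$. A union bound makes this hold for all intervals in $\ii{1,Cn}$ and all such $a,b\le n^4$.

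Let $F(x)$ be the number of jumps from $x$ to $x+1$ in the point-source model. By restriction, Lemma~\ref{lem:range} and another union bound, w.o.p.\ $E_+-x\le n^\delta\sqrt{F(x)}$ for all $0\le x<E_+$. So restriction and the first paragraph apply to every interval $\ii{x+1,x+\ell}$ with $x\ge0$ and $\ell\le n^{-2\delta}(E_+-x)$. Any subinterval of $\ii{1,E_+}$ is a disjoint union of $O(n^{2\delta}\log n)$ such intervals and $O(n^{2\delta})$ further sites. The negative side is symmetric.
\end{proof}

\begin{lemma}\label{lem:edge}
Let $v=\lfloor n^3/(12\rho_c^2)\rfloor$. For each $\eps>0$, w.o.p.
\[
E_\pm=\pm\frac n{2\rho_c}+\frac{U_v}n+O(n^{\chi+\eps}).
\]
Consequently $\bP(i\in\cA_n)=\theta_n(i)+O(n^{\chi-1/2+\eps})$, uniformly in $i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:blocks} and summation by parts, for $j=0,1,2$,
\[
\sum_xx^j\eta(x)=\rho_c\sum_{x\in\cA_n}x^j+O(n^{j+\chi+\eps}).
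\]
The cases $j=0,1$ and \eqref{eq:moments} give $E_\pm=\pm n/(2\rho_c)+U_{\mathcal N}/n+O(n^{\chi+\eps})$. Since $|U_{\mathcal N}|\le n^{3/2+\eps}$ w.o.p., the case $j=2$ gives $\mathcal N=v+O(n^{5/2+\eps})$. Hence $|U_{\mathcal N}-U_v|\le n^{5/4+\eps}$ w.o.p., which proves the first claim. The second follows from the Berry--Esseen theorem, since $U_v/n$ has variance $v/n^2$, which is $n/(12\rho_c^2)+O(n^{-2})$.
\end{proof}

\section{Completing the Proof}\label{sec:complete}

Set $\gamma=(1/2-\chi)/2\in(0,1/20]$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ell=\lceil n^{1/4}\rceil$, and average over the block $\ii{i,i+\ell-1}$. By \eqref{eq:shift} and Lemma~\ref{lem:blocks},
\[
\bP_n(\eta(i)=\s)=\frac{\rho_c}\ell\sum_{j=i}^{i+\ell-1}\bP(j\in\cA_n)+O\bigl(\ell n^{-1/2}+n^\gamma\ell^{\chi-1}\bigr).
\]
Apply Lemma~\ref{lem:edge} with $\eps=\gamma$. Since $\theta_n$ is $Cn^{-1/2}$-Lipschitz, we obtain \eqref{eq:main}.

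We know that $\bP_n\preceq\alpha$. On the other hand, a fixed interval $V$ lies in the flattened interval $I_n$ w.o.p. So by Proposition~\ref{prop:mono}(a), $\bP_n|_V$ dominates $\pi_V$ up to a vanishing error. Hence $\bP_n\to\alpha$, and $\alpha$ has density $\rho_c$ by \eqref{eq:main}. This gives the first inequality in \eqref{eq:bulk}.

For the second, write $\Delta=\Delta_n(i)\ge n^{1/2+\eps}$, and put $\ell=\lfloor\rho_c\Delta/10\rfloor$ and $n'=n-4\ell$. For $|j|\le\ell$, w.o.p.\ $I_{n'}-j\subset I_n$, under any coupling. Proposition~\ref{prop:mono}(a) therefore gives
\[
\bP_n(\eta(i)=\s)\ge\bP_{n'}(\eta(i+j)=\s)-O(n^{-2}).
\]
By Lemma~\ref{lem:edge}, $\ii{i-\ell,i+\ell}\subset\cA_{n'}$ w.o.p. Average over $j$ and apply Lemma~\ref{lem:blocks}. The result is $\bP_n(\eta(i)=\s)\ge\rho_c-C_\eps n^{\gamma/2}\Delta^{\chi-1}$. Since $n^{\gamma/2}\le\Delta^\gamma$, this proves \eqref{eq:bulk}.
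\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:law}]
If a law $\mu$ satisfies $\mu\preceq\alpha$, a monotone coupling gives
\[
\TV(\mu|_W,\alpha|_W)\le\sum_{x\in W}\bigl(\rho_c-\mu(\eta(x)=\s)\bigr).
\]
With $\mu=\bP_n$, the second claim follows from \eqref{eq:bulk}.

For the first claim we may assume $|W|\le n^\gamma$. Let $D$ be the event that the site of $W$ nearest to the origin is visited. Off $D$, the window is empty. Lemma~\ref{lem:edge} gives $\bP(D)=\theta_n(x)+O(n^{-\gamma})$ for every $x\in W$. Take $\mu$ to be the law of $\eta$ given $D$, which is dominated by $\alpha$. Then \eqref{eq:main} yields
\[
\bP(D)\,\TV(\mu|_W,\alpha|_W)\le\sum_{x\in W}\bigl(\rho_c\bP(D)-\bP_n(\eta(x)=\s)\bigr)\le C|W|n^{-\gamma}.
\]
Replacing $\bP(D)$ by $\theta_n(i)$ costs a further $O(n^{-\gamma})$.
\end{proof}

\section{Future Directions}

The range and the shape of the profile in Theorem~\ref{thm:main} are exact, but the error exponent is not: our $\gamma$ is small and not explicit. The conjecture and simulations discussed in \cite{JJM} suggest a fluctuation exponent near $1/4$, which would put the bulk error near $n^{-3/4}$. We prove no matching lower bound on the error.

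Proposition~\ref{prop:law} gives convergence in total variation on bulk windows somewhat longer than $\sqrt n$. It is natural to ask whether every bulk window of length $o(n)$ is admissible. In higher dimensions the proof of Proposition~\ref{prop:mono} still works, but Sections~\ref{sec:layer} and~\ref{sec:var} depend on switching between paths that cross, and an edge profile would require a different argument.

\begin{thebibliography}{BTW87}
\bibitem[BTW87]{BTW} P. Bak, C. Tang and K. Wiesenfeld, \emph{Self-organized criticality: an explanation of the $1/f$ noise}, Phys. Rev. Lett. 59 (1987).
\bibitem[BSS23]{BSS} R. Basu, V. Sidoravicius and A. Sly, \emph{Rotationally invariant first passage percolation: concentration and scaling relations}, preprint (2023).
\bibitem[BK\"U26]{BKU} D. Beck-Tiefenbach, R. Kaiser and J. \"Uberbacher, \emph{Limit shape of single-source stochastic sandpiles with $p$-topplings on $\Z$}, arXiv:2605.10361.
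\bibitem[BKS03]{BKS} I. Benjamini, G. Kalai and O. Schramm, \emph{First passage percolation has sublinear distance variance}, Ann. Probab. 31 (2003).
\bibitem[For25]{Forien} N. Forien, \emph{A new proof of superadditivity and of the density conjecture for Activated Random Walks on the line}, arXiv:2502.02579.
\bibitem[HJJ24]{HJJ} C. Hoffman, T. Johnson and M. Junge, \emph{The density conjecture for activated random walk}, arXiv:2406.01731.
\bibitem[HRS26]{HRS} C. Hoffman, J. Richey and H. Son, \emph{Local density of activated random walk on $\Z$}, arXiv:2601.07816.
\bibitem[JJM26]{JJM} T. Johnson, M. Junge and J. Meisel, \emph{Stationary activated random walk: regularity, heavy tails, and remixing}, arXiv:2609.31843.
\bibitem[Kes93]{Kesten} H. Kesten, \emph{On the speed of convergence in first-passage percolation}, Ann. Appl. Probab. 3 (1993).
\bibitem[LL24]{LL} L. Levine and F. Liang, \emph{Exact sampling and fast mixing of activated random walk}, Electron. J. Probab. 29 (2024).
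\bibitem[LS24]{LS} L. Levine and V. Silvestri, \emph{Universality conjectures for activated random walk}, Probab. Surv. 21 (2024).
\bibitem[Mit20]{Mit} K. Mittelstaedt, \emph{A stochastic approach to Eulerian numbers}, Amer. Math. Monthly 127 (2020).
\bibitem[Rol20]{Rolla} L. T. Rolla, \emph{Activated random walks on $\Z^d$}, Probab. Surv. 17 (2020).
\bibitem[RS12]{RS} L. T. Rolla and V. Sidoravicius, \emph{Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$}, Invent. Math. 188 (2012).
\end{thebibliography}
\end{document}
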